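\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{remark}{Remark}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\W}{\mathcal{W}}
\title{Near Optimal Parallel DFS in Undirected Graphs:\\ Any Number of Updates, or from Scratch}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Khan~\cite{Khan17} showed that a depth first search (DFS) tree of an undirected graph with $n$ vertices and $m$ edges can be repaired after a single update in $\Ot(1)$ parallel time.\footnote{Throughout, $\Ot(\cdot)$ suppresses factors polynomial in $\log n$.} When no earlier tree is available, the best known algorithm with near-linear work takes $\Ot(\sqrt n)$ time~\cite{GGQ23}. We show that neither the earlier tree nor the restriction to one update is needed.
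\begin{enumerate}
\item \emph{Parallel DFS}: A DFS tree of an undirected graph can be computed from scratch, deterministically, in $\Ot(1)$ time using $m$ processors on an EREW PRAM. Both time and work are optimal up to polylogarithmic factors.
\item \emph{Parallel Batch Dynamic and Fault Tolerant DFS}: Any set of vertex and edge updates, however large, can therefore be processed in $\Ot(1)$ time with a linear number of processors.
\end{enumerate}
The same algorithm computes a DFS tree in the semi-streaming model in $\Ot(1)$ passes. The previous bound was $\Ot(\sqrt n)$ passes.
\end{abstract}

\section{Introduction}
Let $G=(V,E)$ be a connected undirected graph with $n$ vertices and $m$ edges. A rooted spanning tree of $G$ is a \emph{DFS tree} if every edge of $G$ joins a vertex to one of its ancestors. One processor finds such a tree in linear time~\cite{Tarjan72}, but each step of the traversal depends on the previous ones. Whether the same task can be done with near-linear work in polylogarithmic parallel time has been open since the first parallel DFS algorithms of the 1980s.

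The dynamic problem has been better understood. If a DFS tree is given and the graph changes by one vertex or one edge, the tree can be repaired in polylogarithmic time~\cite{Khan17}. In this paper we use that repair procedure as a subroutine to solve the unrestricted problem.

\subsection{Existing results}
Reif~\cite{Reif85} proved that finding the lexicographically first DFS tree is P-complete, so parallel algorithms look for an arbitrary DFS tree. Aggarwal and Anderson~\cite{AA88} placed this problem in RNC by a reduction to minimum weight perfect matching; see~\cite{AAK90} for directed graphs. Bipartite matching has recently been shown to be in NC~\cite{CGGRT26}, and we do not claim membership of DFS in NC as new. The route through exact matching, however, needs a large polynomial amount of work. Goldberg, Plotkin and Vaidya~\cite{GPV93} gave a deterministic algorithm with $\Ot(\sqrt n)$ time. Ghaffari, Grunau and Qu~\cite{GGQ23} reached that time with $\Ot(m)$ work. To our knowledge this is the best bound for near-linear work, even with randomization. Related recent progress includes approximate vertex-capacitated flows in almost-linear work and subpolynomial time~\cite{HJLSW25}, and undirected DFS in external memory~\cite{EM26}.

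Sequential fully dynamic algorithms take $\Ot(\sqrt{mn})$ time per update~\cite{BCCK16,BGT19}. In parallel, Khan~\cite{Khan17} preprocesses a graph and its DFS tree with $m$ processors, and then handles one update in $O(\log^3 n)$ time with $n$ processors. A set of $k$ updates consequently takes $O(k\log^3 n)$ time with $m$ processors. For $k\le\log n$ it also takes $O(k\log^{2k+1}n)$ time with $n$ processors.

In the semi-streaming model, Khan and Mehta~\cite{KM19} gave the first algorithm with $o(n)$ passes, and Chang, Farach-Colton, Hsu and Tsai~\cite{CFHT20} reduced the number to $\Ot(\sqrt n)$. Ghosh and Janfaza~\cite{GJ26} obtain $O(\sqrt n)$ passes even for lexicographic DFS in directed graphs. Cheung, Tsai and Yen~\cite{CTY26} study the space needed for one pass.

\subsection{Our Results}
\begin{theorem}\label{thm:main}
Given a connected undirected graph and a vertex $s$, a DFS tree rooted at $s$ can be computed deterministically in $\Ot(1)$ time using $m$ processors on an EREW PRAM.
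\end{theorem}

This removes the two hypotheses of Khan's fully dynamic theorem: that a DFS tree is already known, and that updates come one at a time. For any set of insertions and deletions of vertices and edges, a DFS forest of the resulting graph is obtained in $\Ot(1)$ time. The number of processors is linear in the combined size of the graph and the updates.

Two limitations should be stated. The exponent of the logarithm is a large constant, which we have not tried to optimize. We also do not reduce the number of processors to $n$. For a single update to a preprocessed graph, Khan's bound remains the better one.

\subsection{Applications of Parallel DFS}
Apart from a few simple ways of scanning the edges, our algorithm works with $\Ot(n)$ words. This gives the following.

\begin{theorem}\label{thm:stream}
A DFS tree of a connected undirected graph, with a prescribed root, can be computed deterministically in $\Ot(1)$ passes over a stream of its edges using $\Ot(n)$ space.
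\end{theorem}

\subsection{Overview}
We keep a family $\Q$ of disjoint paths, together with a shallow decomposition of the rest of the graph from which a DFS forest is easy to compute. Initially every vertex is a path of $\Q$. We finish when $\Q$ is empty. Progress is measured by a potential that charges each path a fixed amount plus the logarithm of its length.

The basic move is due to Aggarwal and Anderson~\cite{AA88}. A path gives up a segment at its end, runs through the rest of the graph to another path, and takes over half of that path. They use exact matching to make many such moves while keeping $\Q$ a separator. We instead keep the decomposition of the rest of the graph, and need only maximal packings of triples. This raises two difficulties.

First, the segments given up must be added to the decomposition simultaneously, so they must be separated from each other. A binary search with capacities finds segments that are separated by a small set $X$ of paths of the decomposition. Moving $X$ into $\Q$ would cost as much as the moves gain. We show that either very few members of $X$ are really needed, or these members can themselves be used to merge many paths of $\Q$ (Section~\ref{sec:trim}).

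Second, a move can make a path much longer, which outweighs halving another. We therefore only record the moves, and arrange them into chains of logarithmic length (Section~\ref{sec:chains}). Executing a chain lengthens one path and halves all the others.

\section{Preliminaries}
Let $L=\max\{1000,\lceil\log n\rceil+1\}$, with logarithms to base two. We write $|P|$ for the number of vertices of a path $P$; a single vertex is a path. For a set $X$ of paths, $V(X)$ is the set of their vertices. Two disjoint vertex sets are \emph{adjacent} if an edge joins them. A \emph{DFS forest} consists of a DFS tree for each component.

A procedure is \emph{efficient} if it is deterministic and takes $\Ot(1)$ time and $\Ot(m)$ work on an EREW PRAM. Sorting, prefix sums, list ranking, Euler tour computations on trees, connected components and minimum spanning forests are efficient, and concurrent memory access can be simulated with a logarithmic overhead~\cite{JaJa92}. The only other result we import is the following.

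\begin{theorem}[Khan~{\cite[Sections 4, 5 and 6.1]{Khan17}}]\label{thm:khan}
Given an undirected graph, a DFS forest of it, and one vertex in each tree, a DFS forest with these vertices as roots can be computed deterministically in $O(\log^3 n)$ time using $O(m+n)$ processors on an EREW PRAM. It can also be computed in $O(\log^2 n)$ passes over the edges using $O(n)$ words.
\end{theorem}

We also use two symmetry breaking primitives of a standard kind (compare Luby~\cite{Luby93}). We prove them in Section~\ref{sec:impl}.

\begin{lemma}[Selection]\label{lem:select}
Suppose we are given $M$ objects, a list of groups of objects of total size $\sigma$, and $\Delta\ge1$ with $\sum_g\binom{|g|}{2}\le\Delta M$, where $g$ ranges over the groups. If $M,\sigma,\Delta\le n^{O(1)}$, then at least $M/(8\Delta)$ objects, no two in a common group, can be selected deterministically in $\Ot(1)$ time and $\Ot(M+\sigma)$ work.
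\end{lemma}

A \emph{box} consists of three pairwise disjoint sets of \emph{resources}, called its \emph{sides}. It \emph{offers} every triple that has one resource from each side.

\begin{lemma}[Packing]\label{lem:pack}
Given boxes whose sides have total size $\sigma\le n^{O(1)}$, a maximal family of pairwise disjoint offered triples can be computed deterministically in $\Ot(1)$ time and $\Ot(\sigma)$ work.
\end{lemma}

\section{Reduction Algorithm}
A \emph{layering} of $U\subseteq V$ is a partition of $U$ into paths, called \emph{strands}, each with a positive integer \emph{rank}, subject to the following condition. For every $i$, each component of the subgraph induced by the strands of rank at most $i$ contains at most one strand of rank $i$. The \emph{height} is the largest rank. If $Z$ has rank $i$, the component of this subgraph containing $Z$ is the \emph{cell} of $Z$.

Thus a layering is a vertex ranking of the graph obtained from $G[U]$ by contracting the strands. It generalizes the shallow tree representation of Baswana, Gupta and Tulsyan~\cite{BGT19}.

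\begin{lemma}\label{lem:facts}
A layering of height at most $d$ has the following properties.
\begin{enumerate}
\item Cells are unions of strands. Any two cells are disjoint or nested, and each vertex lies in at most $d$ cells.
\item A connected subset of $U$ lies in the cell of a strand of highest rank among those it meets.
\item If each strand is replaced by at most $c$ disjoint subpaths, possibly none, the new paths form a layering of their union of height at most $cd$.
\item Let $D$ be a connected union of strands, adjacent to distinct vertices $x,y\notin D$. There is a path from $x$ to $y$ with interior in $D$ that meets each strand of $D$ in at most one subpath. We call it a \emph{connector} through $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first two properties follow from the definition. For the third, give the $j$th piece of a strand of rank $i$ the rank $c(i-1)+j$. Two pieces of equal new rank come from different strands of the same old rank $i$. They are therefore not connected through strands of old rank at most $i$. For the fourth, use a path in a spanning tree of $G[D]$ that contains all edges of its strands.
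\end{proof}

\begin{lemma}\label{lem:normal}
Given a layering of $U$ of height $O(L)$, we can efficiently compute a DFS forest of $G[U]$ and a layering of $U$ of height at most $L$.
\end{lemma}
\begin{proof}
Process the ranks in increasing order, keeping a DFS forest of the subgraph induced by the strands processed so far. Root each strand $Z$ of the next rank at one of its ends. Each existing tree $\tau$ is adjacent to at most one such $Z$. If it is, take an edge $(x,y)$ with $x\in\tau$ and $y\in Z$ as deep as possible, reroot $\tau$ at $x$, and hang it from $y$. All neighbors of $\tau$ on $Z$ are now ancestors of $x$, so we again have a DFS forest. Each rank needs one call to Theorem~\ref{thm:khan}.

Next, decompose the final forest into heavy paths~\cite{ST83}, each vertex continuing to a child with largest subtree. Give a heavy path the rank $1+\lfloor\log h\rfloor\le L$, where $h$ is the size of the subtree of its top vertex. Ranks strictly increase from a heavy path to the one above it. Every connected subset of $U$ contains a common ancestor of all its vertices. Hence a connected subset meeting two heavy paths of equal rank also meets one of larger rank, as required.
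\end{proof}

A \emph{state} is a family $\Q$ of vertex-disjoint paths together with a layering of $U=V\setminus V(\Q)$. Its height is that of the layering. Its \emph{potential} is
\[
\Phi=\sum_{P\in\Q}\bigl(4L+\log|P|\bigr).
\]
Each path contributes between $4L$ and $5L$. The next section proves the following.

\begin{theorem}\label{thm:phase}
Given a state of height at most $L$ with $k\ge1$ paths, we can efficiently compute a state of height $O(L)$ whose potential is smaller by at least $k/L^{36}$.
\end{theorem}

We call one application of this theorem a \emph{phase}. Start with the $n$ one-vertex paths and $U=\emptyset$, and after each phase restore the height by Lemma~\ref{lem:normal}. Since $k\ge\Phi/(5L)$, a phase multiplies $\Phi$ by at most $1-1/(5L^{37})$. After $O(L^{38})$ phases we have $\Phi<4L$, so $\Q$ is empty. Lemma~\ref{lem:normal} then gives a DFS tree of $G$, which Theorem~\ref{thm:khan} reroots at $s$. Thus Theorem~\ref{thm:main} reduces to Theorem~\ref{thm:phase}.

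\section{Lowering the Potential}
We describe a phase and bound its number of steps. The implementation of the steps is deferred to Section~\ref{sec:impl}.

\subsection{Trimming Windows}\label{sec:trim}
A \emph{window} of $P\in\Q$ is a subpath containing a designated end of $P$, called its \emph{tip}. To \emph{trim} the window is to remove it from $P$ and make it a strand. If nothing remains of $P$, it leaves $\Q$. Trimming never increases $\Phi$.

Let $X$ be a set of strands. Two disjoint sets of vertices outside $U$ are \emph{$X$-linked} if some path between them has all its interior vertices in $U\setminus V(X)$. A single edge counts as such a path.

\begin{lemma}[Trimming Lemma]\label{lem:trim}
Consider a state of height at most $d=O(L)$, a set $X$ of strands, and a real $t>0$. Let $\W$ be a set of windows on distinct paths, no two of them $X$-linked. We can efficiently find one of the following.
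\begin{enumerate}
\item[(a)] A state of height at most $4d+1$ whose potential is smaller by at least $t$.
\item[(b)] A set $Y\subseteq X$ with $|Y|<t$, and a set $\W'\subseteq\W$ omitting at most $40L|X|$ windows, such that no two windows of $\W'$ are $Y$-linked.
\end{enumerate}
\end{lemma}

In case (b) we may \emph{commit}: move the strands of $Y$ into $\Q$, and trim every window of $\W'$, giving it rank $d+1$. No two of these windows lie in one component of the new $G[U]$, so the result is a state. Its potential has increased by at most $5Lt$.

\begin{proof}
The \emph{territory} of $W\in\W$ is the union of $W$ and the components of $G[U\setminus V(X)]$ adjacent to $W$. By hypothesis, distinct territories are disjoint and nonadjacent.

The procedure discards windows in iterations. A vertex of $V(X)$ has the \emph{label} $W$ if it is adjacent to the territory of $W$ and $W$ has not been discarded. A vertex may have several labels. A strand is \emph{labelled} if it has a labelled vertex.

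Let $z_1,\dots,z_p$ be the labelled vertices of a labelled strand, in order. The strand has \emph{cuts} $0,\dots,p$. To \emph{staff} cut $i$ is to choose a label of $z_i$ (if $i\ge1$) and a label of $z_{i+1}$ (if $i<p$). When both are chosen, they must be different.

\medskip\noindent\emph{An iteration.}
Let $N$ be the number of labelled strands. If $N<t$, stop with outcome (b). Otherwise staff a maximal collection of cuts, with at most one cut per strand and no window used twice. Then use the remaining windows to staff a second maximal collection, which gives at most one further, different cut to each strand that received one. A strand with two staffed cuts is \emph{served}. If at least $9N/10$ strands are served, stop with outcome (a). Otherwise discard all windows used in the two collections, at most $4N$ in number, and begin a new iteration.

\medskip\noindent\emph{Few windows are discarded.}
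Divide the labelled vertices of a strand into \emph{blocks}, putting $z_i$ and $z_{i+1}$ in the same block exactly when both have the same single label. When windows are discarded, a block either loses all its labels and vanishes, or lies within one new block. So the number $b$ of blocks never increases.

Consider an unserved strand and the $b+1$ cuts at the boundaries of its blocks, including cuts $0$ and $p$. By maximality, at least $b$ of these cannot be staffed from the surviving windows. At each such cut, either an adjoining block vanishes, or the two adjoining blocks are left with the same single label and fuse. If $v$ blocks vanish and $f$ cuts fuse, then $2v+f\ge b$. At most $b-v-f\le b/2$ blocks remain.

Let $\Psi$ be the sum of $1+\lfloor\log b\rfloor$ over the labelled strands, so that $\Psi\le LN\le L|X|$. An iteration that does not stop lowers $\Psi$ by at least $N/10\ge\Psi/(10L)$. There are therefore $O(L^2)$ iterations. Each discards at most $40$ times as many windows as the drop in $\Psi$, so at most $40L|X|$ are discarded in all.

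\medskip\noindent\emph{Outcome (b).}
Let $Y$ be the labelled strands and $\W'$ the surviving windows. A path between two of these windows with interior in $U$ must meet $V(X)$. Its first vertex in $V(X)$ is labelled, and so lies in $V(Y)$.

\medskip\noindent\emph{Outcome (a).}
Move every unserved labelled strand into $\Q$. For a served strand with staffed cuts $i<j$, remove from it the segments
\[
[z_1,z_i],\qquad [z_{i+1},z_j],\qquad [z_{j+1},z_p],
\]
where the first is absent if $i=0$ and the last is absent if $j=p$.

Suppose the window $W$ of the path $P$ was chosen at the vertex $z$ for one of these two cuts. Some $w\in W$ is joined to $z$ by an edge, or by a connector through a component of $G[U\setminus V(X)]$ in the territory of $W$. Cut off the part of $W$ from its tip up to but excluding $w$, and extend what remains of $P$ from $w$ to $z$. The middle segment now joins two paths of $\Q$ into one, and each outer segment extends one further path. All these paths are disjoint, because the territories are disjoint and each window is used once.

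A served strand thus turns $q\le4$ paths into $q-1$ paths. This changes $\Phi$ by at most $5L(q-1)-4Lq\le-L$. The total change is at most
\[
-\tfrac{9}{10}NL+\tfrac1{10}N\cdot5L\le-N\le-t.
\]

Each old strand leaves at most four subpaths, so these have a layering of height at most $4d$ by Lemma~\ref{lem:facts}. Make the nonempty cut-off parts strands of rank $4d+1$. They lie in distinct territories, and every labelled vertex has left $U$. So no two of them lie in one component of the new $G[U]$, and we have a state.
\end{proof}

\subsection{Growing Chains}\label{sec:chains}
Fix the initial state of the phase, with $k$ paths and height at most $L$, and put $r=L+2$. In this subsection the state does not change. We only mark vertices and record links.

A path with $p$ vertices has two \emph{halves}. These are its first $\lceil p/2\rceil$ vertices from either end, each ordered starting from that end. Each half has a \emph{marked} prefix, initially empty, and its first unmarked vertex is its \emph{head}. A path \emph{retires} when one of its halves becomes completely marked. The halves share a vertex when $p$ is odd, but marking that vertex retires the path, and we count it in the prefix that reached it.

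A \emph{link} between two vertices outside $U$ is an edge between them or a cell adjacent to both. The paths that have not retired are partitioned into sequences called \emph{chains}, initially of length one. Each of these paths has one half designated as its \emph{entry half} and the other as its \emph{exit half}. If $P'$ follows $P$ in a chain, we hold a link from the head of the exit half of $P$ to a vertex in the entry half of $P'$. A chain of length $r$ is \emph{complete}.

Every strand has a \emph{cell capacity} $L^{24}$, and every path has a \emph{collision capacity} $L^{12}$. Both last for the whole phase. Let $X$ be the current set of strands whose capacity is used up. Call a path \emph{saturated} if its collision capacity is used up. We maintain the following invariant.
\begin{itemize}
\item[(I)] The sets of marked vertices of two distinct unsaturated paths are not $X$-linked.
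\end{itemize}
Enlarging $X$ or saturating a path cannot violate (I).

\subsubsection*{A round}
If fewer than $k/2$ paths lie in incomplete chains, we stop with the \emph{chain ending}. Otherwise choose $j<r$ such that the chains of length $j$ contain at least $k/(2r)$ paths. The first paths of these chains are \emph{active}. Their number $a$ is at least $k/(2r^2)$. Each active path $P$ receives an \emph{attack capacity} $4L$ for this round. Let $S_P$ be the unmarked part of its entry half.

An \emph{option} of $P$ at $x\in S_P$ is a link from $x$ to a vertex $y$ of another path $P'$, its \emph{target}, of one of two kinds.
\begin{itemize}
\item An \emph{attack}: $P'$ is active and $y\in S_{P'}$.
\item A \emph{collision}: $y$ is marked.
\end{itemize}
Assigning an option uses one unit of the target's attack or collision capacity, according to its kind. If the link is the cell of $Z$, it also uses one unit of the capacity of $Z$. Used capacity is never returned. An option is \emph{blocked} if a capacity it needs is used up.

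All active paths now perform a simultaneous binary search. Number the vertices of $S_P$ from $1$, and start with $\ell_P=0$ and $h_P=|S_P|+1$. In one step, each $P$ with $h_P-\ell_P\ge2$ requests one option at a position in $(\ell_P,\mu_P]$, where $\mu_P=\lfloor(\ell_P+h_P)/2\rfloor$. We compute a maximal assignment of options within the remaining capacities. If $P$ receives an option, $h_P$ becomes its position and $P$ \emph{holds} it in place of any earlier one. If not, all options of $P$ in that range are blocked, and $\ell_P$ becomes $\mu_P$.

After at most $L$ steps, $h_P=\ell_P+1$ for every $P$. Let $W_P$ be the first $\ell_P$ vertices of $S_P$. All options of $P$ at vertices of $W_P$ are blocked. Moreover, either $W_P=S_P$, or $P$ holds an option at the vertex immediately after $W_P$.

Call an active path \emph{good} if its attack capacity is not used up. At most $aL$ options were assigned in this round, so at least $3a/4$ active paths are good.

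\begin{lemma}\label{lem:mark}
Marking $W_P$ for every $P$ in any set of good paths preserves (I).
\end{lemma}
\begin{proof}
Suppose marked vertices $x\in P$ and $y\in P'$ of distinct unsaturated paths become $X$-linked. One of them is newly marked, say $x\in W_P$. By Lemma~\ref{lem:facts}(2), $x$ and $y$ are joined by an edge or by the cell of a strand outside $X$. If $y$ was marked before the round, this link is a collision with an unsaturated target. Otherwise $y\in W_{P'}$, and it is an attack with a good target. In both cases it is an unblocked option at a vertex of $W_P$, a contradiction.
\end{proof}

If at least $a/4$ good paths hold collisions, we stop with the \emph{collision ending}. Otherwise at least $a/2$ good paths $P$ have $W_P=S_P$ or hold an attack. Take these paths as objects in Lemma~\ref{lem:select}. For each active $P'$, form a group from the objects that hold an attack on $P'$, together with $P'$ if it is an object. A group has at most $4L+1$ members and an object is in at most two groups, so we may take $\Delta=4L$. This selects at least $a/(64L)$ paths. The targets of the selected attacks are distinct, and none of them is selected.

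For each selected $P$, mark $W_P$, and remove $P$ and its outgoing link (if any) from its chain. If $W_P=S_P$, then $P$ retires. Otherwise interchange the entry and exit halves of $P$, and put $P$ at the front of its target's chain, with its attack as the link. Only entry halves of first paths receive marks, so all retained links remain valid. This ends the round.

\begin{lemma}\label{lem:rounds}
There are at most $L^5$ rounds. At the end, $|X|\le k/L^{18}$ and at most $k/L^6$ paths are saturated.
\end{lemma}
\begin{proof}
Let $\Gamma$ be the sum of the squared lengths of the chains, plus $2r$ for every retired path. Then $0\le\Gamma\le2rk$. A selected attack replaces two chains of length $j$ by chains of lengths $j-1$ and $j+1$, which raises $\Gamma$ by $2$. A retirement raises it by $2r-2j+1\ge2$. So every finished round raises $\Gamma$ by at least $k/(64r^2L)$, and there are at most $128r^3L+1\le L^5$ rounds.

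At most $kL^6$ options are assigned in all. Dividing by the capacities gives the other two bounds.
\end{proof}

\subsection{Preparing the Plans}
We now form \emph{plans}, each of which will lower $\Phi$ by at least one, and trim the marked prefixes they need. The word \emph{cell} continues to refer to the initial layering. Put
\[
t_1=k/L^{36},\qquad t_2=k/L^{34}.
\]
If a call to Lemma~\ref{lem:trim} returns outcome (a), the phase ends with that state. Below we describe how to continue after outcome (b).

\subsubsection*{The chain ending}
A plan is a retired path, or a complete chain with its links. There are at least $k/(2r)\ge k/L^4$ plans, and they share no paths. Drop the plans containing a saturated path, at most $k/L^6$ in number.

The windows of a remaining plan are the completely marked half of its retired path, or the nonempty marked prefixes of the exit halves in its chain. By (I), no two windows are $X$-linked. Apply Lemma~\ref{lem:trim} with $X$ and $t_1$, obtaining $Y_1$, and commit. Drop the plans that have an omitted window, at most $40k/L^{17}$ in number. Put $Y_2=\emptyset$.

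\subsubsection*{The collision ending}
At least $k/(8r^2)$ good paths hold a collision. We call the holder its \emph{source}. Give the paths distinct $L$-bit names, and call the ends of each path left and right. Classify each collision by three things: the first bit in which the names of source and target differ, the value of that bit for the source, and whether its vertex $y$ is in the left or the right marked prefix of the target.

The collisions in the largest class are the plans. There are at least $k/(32r^2L)\ge k/L^4$ of them, and no path is both a source and a target. Drop the plans with a saturated source, at most $k/L^6$ in number. Mark $W_P$ for every remaining source $P$. By Lemma~\ref{lem:mark}, (I) still holds.

We first trim the targets. The window of a target is its marked prefix on the chosen side. Every target accepted a collision in the last round, so it was unsaturated when that round began, and its marks have not changed since. By (I) at that time, no two of these windows are $X$-linked. Apply Lemma~\ref{lem:trim} with $X$ and $t_1$, obtaining $Y_1$, and commit. Drop the plans whose target's window was omitted. There are at most $40L|X|\cdot L^{12}\le40k/L^5$ of them.

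We next trim the sources in the new state. The window of a remaining source is the marked prefix of its entry half, if this is nonempty. Let $X'$ consist of $X\setminus Y_1$ and the new strands that were trimmed from saturated targets. Then $|X'|\le2k/L^6$.

No two source windows are $X'$-linked. Indeed, follow a supposed linking path from one of them to its first subsequent vertex outside the initial set $U\setminus V(X)$. That vertex is a marked vertex of another source or of an unsaturated target, which contradicts (I).

Apply Lemma~\ref{lem:trim} with $X'$ and $t_2$, obtaining $Y_2$, and commit. Drop the plans whose source's window was omitted, at most $80k/L^5$ in number.

\subsubsection*{Making the plans disjoint}
In either ending, drop a plan if one of its cells contains a strand of $Y_1\cup Y_2$, or if its target's window belongs to $Y_2$. An initial strand lies in at most $L$ cells, each used by at most $L^{24}$ plans. A target has at most $L^{12}$ plans. So this step drops at most $(t_1+t_2)L^{25}\le2k/L^9$ plans. Since $L\ge1000$, at least $k/(2L^4)$ plans survive all the steps.

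Two plans \emph{conflict} if they share a path, or if a cell of one intersects a cell of the other. Intersecting cells are nested. For a fixed plan, the number of plans that share a path with it, or have a cell containing one of its cells, is at most
\[
L^{12}+r\cdot L\cdot L^{24}\le L^{27}.
\]
Apply Lemma~\ref{lem:select} with the conflicting pairs as groups and $\Delta=L^{27}$. We obtain at least $k/(16L^{31})\ge k/L^{32}$ plans, no two of which conflict.

\subsection{Executing the Plans}
Every cell of a selected plan is still a connected union of strands. We can therefore realize a link by an edge or by a connector through its cell. After the trimming, the head at which a link starts is an end of its path. In each of the following cases we compare with the contribution of the plan's paths to the \emph{initial} potential.

\begin{enumerate}
\item \textbf{A retired path.} It has vanished or has at most half of its vertices left. The gain is at least $1$.

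\item \textbf{A collision.} Follow the source to its head, and then follow the link to $y$. Continue along the target's trimmed window, away from its tip, and then along the rest of the target. Two paths have become one, so the gain is at least $8L-5L\ge1$.

\item \textbf{A chain with two intersecting cells.} The larger cell is adjacent to both heads at which these two links start. Join these two paths by a connector through it. The gain is again at least $8L-5L$.

\item \textbf{A chain $P_1,\dots,P_r$ with pairwise disjoint cells.} Follow $P_1$ to the head of its exit half, and take the link into the entry half of $P_2$. Follow $P_2$ to the head of its exit half, and continue in this way through $P_r$. The resulting path contributes at most $L$ more than $P_1$ did. For each $i\ge2$, what remains of $P_i$ is the part of its entry half strictly before the point of entry. This is empty or a path with at most half the initial number of vertices. The gain is at least $(r-1)-L=1$.
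\end{enumerate}

\subsection*{Correctness and Analysis}
The selected plans use disjoint paths and disjoint cells, so the new paths are disjoint. Before their execution the height is at most $L+2$. A strand then loses at most one subpath, either to a connector or as a target's window. By Lemma~\ref{lem:facts}(3) we obtain a state of height at most $2L+4$. The initial paths outside the selected plans have only been trimmed. Thus $\Phi$ has dropped by at least
\[
k/L^{32}-5L(t_1+t_2)\ge k/L^{36}.
\]
If instead the first call to Lemma~\ref{lem:trim} returned outcome (a), the drop is at least $t_1$. If the second did, it is at least $t_2-5Lt_1\ge t_1$. In both cases the height is $O(L)$. This proves the height and potential bounds of Theorem~\ref{thm:phase}.

A phase consists of at most $L^6$ binary search steps, $O(L^2)$ iterations of Lemma~\ref{lem:trim}, and at most $L^5+1$ selections. It remains to implement these efficiently.

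\section{Implementation in the Parallel Environment}\label{sec:impl}
\subsection{Basic Primitives}
\begin{proof}[Proof of Lemma~\ref{lem:select}]
We first give every object a sign so that at most half of the pairs inside groups, counted once per group, have equal signs. Place the objects at the leaves of a balanced binary tree, all with sign $+1$, and process the tree bottom-up. At a node whose children hold the sets $A$ and $B$, compute $\sum_g s_g(A)s_g(B)$, where $s_g(A)$ is the sum of the signs in $g\cap A$. If this is positive, flip all signs in $B$. At most half of the pairs between $A$ and $B$ now agree, and later flips do not change their agreement. Each level needs only sorting and prefix sums.

Split each group by sign and repeat, $\lceil\log(2\Delta)\rceil$ times in all. The sign sequences divide the objects into fewer than $4\Delta$ classes, with at most $M/2$ pairs lying in a common group and a common class. In every intersection of a group with a class, delete all objects but the first. At least $M/2$ objects survive. Return the largest surviving class.
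\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:pack}]
First suppose that $N$ triples are listed explicitly, and let $\nu$ be the largest number of disjoint ones. For $j=\lfloor\log N\rfloor,\dots,0$, let $V_j$ be the set of resources lying in at least $2^j$ remaining triples. Let $E_j$ be the remaining triples that meet $V_j$, and set them aside.

Every triple meets some $V_j$, so the largest $V_j$ has size at least $\nu/(1+\log N)$. For this $j$ we have $|E_j|\ge2^j|V_j|/3$, and every resource lies in fewer than $2^{j+1}$ triples of $E_j$. Apply Lemma~\ref{lem:select} to $E_j$, with one group per resource and $\Delta=3\cdot2^j$. It returns at least $|V_j|/72$ disjoint triples. Accept them, and delete from the list all triples that meet them. This lowers $\nu$ by at least the number accepted. After $O(\log^2N)$ repetitions the accepted family is maximal.

Now consider boxes. For a box with three nonempty sides, let $\mu$ be the size of its largest side. List $\mu$ triples by running through the three sides simultaneously and cyclically. A resource in a side $A$ occurs at most $2\mu/|A|$ times in this list. Find a maximal disjoint family among the triples listed by all boxes, and delete its resources from all sides.

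Every listed triple has lost a resource. So in each box some side $A$ accounts for at least $\mu/3$ of the listed triples, and has lost at least $|A|/6$ resources. The product of the three side sizes shrinks by a factor of at least $6/5$. After $O(\log\sigma)$ repetitions every box has an empty side, and the family is maximal.
\end{proof}

\subsection{Implementation of a Phase}\label{sec:boxes}
We represent a remaining capacity $c$ by $c$ separate resources. All capacities are $\Ot(1)$. We sometimes require the resources from two sides of a box to belong to different paths. To enforce this, replace the box by $2L$ boxes, one for each bit position and value. Each keeps, in one of the two sides, the paths whose names have that value, and in the other side those with the opposite value.

\begin{enumerate}
\item \textbf{A binary search step.} Each requesting path has one request resource. For each strand $Z$ we form a box with the following sides: the paths whose requested range is adjacent to the cell of $Z$; the remaining capacity of $Z$; and the remaining attack or collision capacities of the paths $P'$ for which $S_{P'}$ or the marked set, respectively, is adjacent to that cell. The requester and the target must differ. Links that are edges are handled by one box per requester, with a private dummy resource in place of $Z$. Each vertex lies in at most $L$ cells, so the total size is $\Ot(m)$.

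\item \textbf{Staffing cuts.} Cut $i$ of $Z$ gives a box whose sides are $\{Z\}$, the available labels of $z_i$, and the available labels of $z_{i+1}$. The two labels must differ. For cuts $0$ and $p$, a private dummy replaces the missing side. Territories are disjoint, so there are at most $m$ pairs of a vertex and one of its labels. The total size is again $\Ot(m)$.
\end{enumerate}

In both cases Lemma~\ref{lem:pack} gives the required maximal collection, and we remember which box offered each triple. One more scan of the edges finds the endpoints of the chosen links.

Cells and territories need $O(L)$ computations of connected components. Connectors that are built at the same time run through disjoint unions of strands. They are all found from one spanning forest of these unions that contains the strand edges. The conflicting pairs of plans number at most $kL^{27}$, and are listed from the at most $L$ cells containing each cell. Cutting and joining paths is done by list ranking.

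\subsection{Analysis}
Every step is efficient and a phase has $\Ot(1)$ steps, which completes the proof of Theorem~\ref{thm:phase}. The whole algorithm has $O(L^{38})$ phases, so it takes $\Ot(1)$ time and $\Ot(m)$ work. Distributing this work over $m$ processors proves Theorem~\ref{thm:main}.

For a disconnected graph, add a vertex adjacent to all others, use it as the root, and delete it afterwards. A batch of updates can be applied to the vertex and edge lists by sorting. This yields the dynamic result.

\begin{theorem}[Parallel Batch Dynamic and Fault Tolerant DFS]
Given an undirected graph and any set of vertex and edge updates, a DFS forest of the updated graph can be computed deterministically in $\Ot(1+(m+n)/p)$ time using $p$ processors on an EREW PRAM. Here $n$ and $m$ count the vertices and edges that occur in the graph or in the updates.
\end{theorem}

\section{Applications in other models of computation}
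We prove Theorem~\ref{thm:stream}. The state, cells, territories, marks, chains, capacities and plans occupy $\Ot(n)$ words, and so do the inputs of the selections in Section~4. Components and spanning forests take one pass each. So do the labelled vertices, the endpoints of links and connectors, and the deepest edges in Lemma~\ref{lem:normal}. Rerooting takes $O(\log^2n)$ passes by Theorem~\ref{thm:khan}.

Only the packings of Section~\ref{sec:boxes} remain. They have $\Ot(n)$ boxes and $\Ot(n)$ resources. Each \emph{membership} of a resource in a side can be generated from the stored data, alone or together with one edge of the stream. The next lemma therefore completes the proof. It combines the standard techniques of weight doubling and cycle cancelling.

\begin{lemma}
Suppose there are $\Ot(n)$ boxes and resources, and the memberships are given by a stream of polynomial length, possibly with repetitions. A maximal family of disjoint offered triples can be found deterministically in $\Ot(1)$ passes and $\Ot(n)$ space.
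\end{lemma}
\begin{proof}
Treat repeated memberships as distinct, so that each box offers a multiset of triples. Let $M\le n^{O(1)}$ be a power of two that bounds their total number. Let $\nu$ be the largest number of disjoint triples.

Give every triple weight $1/M$. The \emph{load} of a resource is the total weight of the triples containing it, and a resource \emph{freezes} once its load is at least $1/2$. Repeatedly double the weight of each triple with no frozen resource. Loads never exceed $1$, and after $\log M$ steps every triple has a frozen resource. Hence at least $\nu$ resources are frozen, and the total weight $w$ is at least $\nu/6$.

Each step takes two passes. The first counts the unfrozen memberships in every side. In the second, an unfrozen membership adds to the load of its resource the current weight increment times the product of the counts of the other two sides. We store all the counts and freezing times. From these we can compute the final total weight of the triples using any membership as it arrives.

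In one more pass, insert the memberships with these weights as edges of a bipartite graph between resources and sides, merging parallel edges. Whenever a cycle appears, alternately raise and lower its weights until an edge has weight zero, and delete that edge. We end with a forest, hence with $\Ot(n)$ memberships, and all weighted degrees are preserved. All weights are multiples of $1/M$.

The three sides of a box have equal weighted degree. Distribute this amount over the triples of retained memberships, in proportion to the product of their three weights. This gives total weight $w$ with all loads at most $1$. The resources of a maximal disjoint family of retained triples meet every retained triple. Such a family, which we compute in memory, therefore has at least $w/3\ge\nu/18$ triples.

Accept it, delete its resources, and repeat. After $O(\log n)$ repetitions $\nu=0$.
\end{proof}

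\section{Conclusion}
Undirected DFS can be solved deterministically with near-linear work in polylogarithmic time, and with near-linear space in polylogarithmically many passes. The parallel time for a batch of updates is therefore polylogarithmic whatever its size.

The exponents in our bounds are far too large for practical use, and reducing them is a natural next step. We also leave open the question, raised in~\cite{Khan17}, of maintaining a DFS tree under a long sequence of updates in $\Ot(1)$ time per update with only $n$ processors. Our method does not extend to directed graphs, because it relies throughout on undirected connectivity.

\end{document}
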